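\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Hh{\mathbb H}
\newcommand\G{\mathcal G}
\newcommand\T{\mathcal T}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Fourier non-uniqueness at $\sqrt{3n}$]{Splitting for parabolic coboundaries and Fourier non-uniqueness at the radii $\sqrt{3n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every odd dimension there is an infinite dimensional space of radial Schwartz functions which vanish to third order, together with their Fourier transforms, at all radii $\sqrt{3n}$. This answers in the negative a uniqueness question of Cohn, Kumar, Miller, Radchenko and Viazovska. The functions come from a splitting for the cube of the coboundary operator of a horocycle map.
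\end{abstract}
\maketitle

\section{Introduction}

Radchenko and Viazovska \cite{RV} proved that an even Schwartz function on the line is determined by its values and those of its Fourier transform at the points $\sqrt n$. Radial functions in any dimension are treated in \cite{BRS}. Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV} proved a second order version, with radii $\sqrt{2n}$, in dimensions $8$ and $24$, and used it to prove universal optimality of the $E_8$ and Leech lattices. In \cite[Open Problem 7.1]{CKMRV} they asked whether the pattern continues: \emph{if a radial Schwartz function $f$ on $\R^d$ satisfies
$$
f^{(j)}(\sqrt{kn})=\widehat f^{\,(j)}(\sqrt{kn})=0\qquad(n\ge0,\ 0\le j<k),
$$
must $f$ vanish identically?} Here the derivatives are radial.

For $k\ge3$ the maps $\tau\mapsto\tau+2/k$ and $\tau\mapsto-1/\tau$ generate a non-discrete group, so the modular constructions do not apply. Density does not decide the question either. Counted with multiplicity, the nodes have the least density allowed by Kulikov's theorem on interpolation formulas \cite{Ku}. This is the borderline between the uniqueness and non-uniqueness theorems of Kulikov, Nazarov and Sodin \cite{KNS}. Talebizadeh Sardari \cite{S} found formulas with higher derivatives on other sets of nodes. The closest non-uniqueness results that we know are those of Radchenko and Stoller \cite{RS}, for sets built from totally real number fields, and of Bondarenko and Seip \cite{BS}, for functions outside the Schwartz class.

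In this paper we show that the answer is no. Uniqueness fails for $k=3$ in every odd dimension.

We state the problem in terms of coboundaries of horocycle maps, as in the work of Damjanovi\'c and Tanis \cite{DT} on $\Z^2$ parabolic actions. The cohomological equation of one horocycle map has infinitely many obstructions. They make a second parabolic generator act on these obstructions, and its ergodicity forces them to vanish. A splitting then corrects approximate cocycles to exact ones. Our proof has two analogous steps. Our parabolic elements do not commute, so there is no tensor product decomposition, and ergodicity has to be replaced by a spectral gap. We obtain the gap by the method of Bourgain and Gamburd \cite{BG}, as adapted to non-compact groups in \cite{BY,BIS}. The passage to holomorphic generating functions is taken from \cite{RV,CKMRV}. A cohomological view of the case $k=1$ is developed in \cite{GV}.

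\subsection{Description of the operators}

Throughout, $d$ is odd, $\kappa=d/2$, $\varepsilon\in\{1,-1\}$, and $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. The radial Schwartz functions are the smooth vectors of an irreducible unitary representation of the double cover of $SL(2,\R)$. In this representation
$$
L_1f=(e^{2\pi i|x|^2/3}-1)f
$$
is the coboundary operator of a horocycle map. Let $L_2$ be its conjugate by the Fourier transform. We look for nonzero solutions of $L_1^3a=L_2^3b$.

For $\tau$ in the upper half-plane $\Hh$ put $e_\tau(x)=e^{\pi i\tau|x|^2}$, so that $\widehat{e_\tau}=(\tau/i)^{-\kappa}e_{-1/\tau}$. In the variable $\tau$ the operator $L_1$ becomes
$$
LG(\tau)=G(\tau+\tfrac23)-G(\tau).
$$
For a function $F$ on $\Hh$ and a set $\Omega\subset\Hh$ write
$$
F^\sharp=(\Im\tau)^{\kappa/2}|F|,\qquad \|F\|_\Omega=\|F^\sharp\|_{L^2(\Omega)},\qquad h(\tau)=\frac{\max(1,|\tau|^2)}{\Im\tau},
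$$
where $L^2$ refers to hyperbolic area. Let $\G$ be the space of holomorphic $G$ such that $G^\sharp$ is bounded by a polynomial in the height $h$ and
\begin{equation}\label{sym}
G(-1/\tau)=-\varepsilon(\tau/i)^\kappa G(\tau).
\end{equation}
For each $x$, the function $\tau\mapsto e_\tau(x)-\varepsilon\widehat{e_\tau}(x)$ belongs to $\G$. Write $\lg=\log_9$, and for $\beta>0$ set
$$
w(Y)=9^{\beta(\lg Y)^2},\qquad
\|G\|_*=\sup_{Y\ge1}\frac{\|G\|_{\{h\le Y\}}}{w(Y)},\qquad
\|F\|_\circ=\sup_{\Hh}\frac{F^\sharp}{w(h)^{1/2}}.
$$

\subsection{Results}

In Section \ref{s:non} we prove the main result.

\begin{theorem}\label{non}
Let $d$ be odd and $\varepsilon=\pm1$. The radial Schwartz functions $f$ on $\R^d$ such that $\widehat f=\varepsilon f$ and
$$
f(\sqrt{3n})=f'(\sqrt{3n})=f''(\sqrt{3n})=0\qquad\text{for all integers }n\ge0
$$
form an infinite dimensional space.
\end{theorem}

Thus uniqueness cannot be restored by adding finitely many linear conditions. The proof uses the following estimate, which is proved in Section \ref{s:split}.

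\begin{theorem}\label{split}
Let $d$ be odd and $\varepsilon=\pm1$. There are $\beta\in(0,10^{-3}]$ and a subspace $\G_0\subset\G$ of finite codimension such that
$$
\|G\|_*\le\|L^3G\|_\circ\qquad\text{for all }G\in\G_0.
$$
\end{theorem}

This is a splitting in dual form. By the Hahn--Banach theorem it corrects an approximate solution of $\widehat{L_1^3a}=\varepsilon L_1^3a$ to an exact one, up to finitely many obstructions, and it bounds the correction in terms of the error.

\section{Preliminaries}

\subsection{Conventions}

Besides $\beta$ we use a parameter $\eta\in(0,1/100)$. The constants $C$ and the implied constants may depend on $d,\eta,\beta$, but never on $G$, $Y$ or $\ell$. An \emph{absolute} constant is also independent of $\eta$ and $\beta$.

For a complex measure $\nu$ on $\Hh$ put $\langle\nu,F\rangle=\int(\Im\tau)^{\kappa/2}F\,d\nu$. Its mass is its total variation. If $g\in SL(2,\R)$ has lower row $(c,c')$, put $F|g=(c\tau+c')^{-\kappa}F(g\tau)$. This is a right action up to constants of modulus one, and $(F|g)^\sharp=F^\sharp\circ g$. In particular it preserves the norm $\|\cdot\|=\|\cdot\|_\Hh$, whose inner product we denote by $(\cdot,\cdot)$.

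For $G\in\G$, both $G^\sharp$ and $h$ are invariant under $\tau\mapsto-1/\tau$. The function $\log h$ is $1$-Lipschitz in the hyperbolic metric, and $\{h\le Y\}$ is compact, of area $O(Y)$. The mean value inequality and the definition of $w$ give, for fixed $a>0$ and large $Y$,
\begin{equation}\label{basic}
G^\sharp\ll w(2h)\|G\|_*,\qquad w(aY)\asymp Y^{2\beta\lg a}w(Y).
\end{equation}

\subsection{The induced relations}

For $r\in\Lambda=1+\frac23\Z$ and $\sigma\in\Hh$ set
$$
Q_r(\sigma)=(\sigma/i)^{-\kappa}G(r-1/\sigma).
$$
Then $Q_r^\sharp(\sigma)=G^\sharp(r-1/\sigma)$ and
\begin{equation}\label{height}
h(r-1/\sigma)=\max(|\sigma|^2,|r\sigma-1|^2)/\Im\sigma.
\end{equation}
The map $\tau\mapsto-1/\tau$ sends $r-1/\sigma$ to $-1/r-1/(r^2\sigma-r)$. So for $G\in\G$ and $r=1,\pm3$, equation \eqref{sym} gives
\begin{equation}\label{QS}
Q_{-1/r}(r^2\sigma-r)=|r|^{-\kappa}\zeta^{\operatorname{sgn}r}Q_r(\sigma),\qquad\zeta=-\varepsilon e^{-\pi id/4}.
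\end{equation}
The constant is found by letting $\sigma\to i\infty$. Since $d$ is odd, $\zeta^4=-1$.

The combinations
\begin{equation}\label{res}
\begin{aligned}
R_0&=Q_1-Q_{-1}-3Q_{1/3}+3Q_{-1/3},\\
R_\pm&=Q_{\pm3}-5Q_1-5Q_{-1}+9Q_{\mp1/3}
\end{aligned}
\end{equation}
annihilate quadratic polynomials in $r$. Hence, for any function $G$, each is a fixed linear combination of the functions $(\sigma/i)^{-\kappa}(L^3G)(r-1/\sigma)$ with $r\in\Lambda$, $|r|\le3$.

\subsection{Reduction of the height}

For $G\in\G$ put
\begin{gather*}
U(Y)=\sup_{h\le Y}G^\sharp,\qquad E(Y)=\sup_{h\le Y}(L^3G)^\sharp,\qquad
\mu(\sigma)=\max_{r=\pm1,\pm1/3}Q_r^\sharp(\sigma),\\
m(\tau)=\max\{G^\sharp(z):z\in\tau+\tfrac23\Z,\ |\Re z|\le1\}.
\end{gather*}
The last set contains three consecutive points of the progression. Summing third differences gives
\begin{equation}\label{line}
G^\sharp(\tau)\ll(1+|\Re\tau|)^3\big(m(\tau)+E(Ch(\tau))\big).
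\end{equation}

\begin{lemma}\label{reduce}
\textup{(a)} There are finite sets $\Gamma_n\subset SL(2,\R)$, $n\ge0$, such that for $|\Re\sigma|\le9^n+1$ and $\Im\sigma\le1$,
$$
\mu(\sigma)\le C^n9^{n^2/2}\Big(\max\big\{G^\sharp(g\sigma):g\in\Gamma_n,\ h(g\sigma)\le\tfrac{11\cdot9^n}{\Im\sigma}\big\}+E\big(\tfrac{C\,81^n}{\Im\sigma}\big)\Big).
$$
\textup{(b)} There is a closed set $Z$, within bounded distance of finitely many geodesic rays, such that for $Y\ge2$,
$$
U(Y)\le e^{C\log^2Y}\Big(\sup_{Z\cap\{h\le CY\}}G^\sharp+E(CY)\Big).
$$
\end{lemma}

\begin{proof}
By \eqref{QS}, $Q_1^\sharp(\sigma)=Q_{-1}^\sharp(\sigma-1)$ and $Q_{\pm1/3}^\sharp(\sigma)=Q_{\mp3}^\sharp((\sigma\mp3)/9)$. Let $j$ be an integer nearest to $\Re\sigma$. Use $R_0$ to move from $\sigma$ to $\sigma-j$ in unit steps, and use $R_\pm$ to estimate $Q_{\pm3}$. This gives
\begin{equation}\label{step}
\mu(\sigma)\le\mu(\sigma-j)+C(1+|j|)\Big(\max_{k,\pm}\mu\big(\tfrac{\sigma-k\pm3}9\big)+E\big(C\tfrac{1+|\sigma|^2}{\Im\sigma}\big)\Big),
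\end{equation}
where $k$ runs over the integers from $0$ to $j$.

Part (a) holds for $n=0$ by \eqref{height}. It follows for all $n$ by induction from \eqref{step}, since the new points have real part at most $9^{n-1}+1$ in modulus and imaginary part $\Im\sigma/9$.

For (b), let $Z$ be the union of a large set $\{h\le C\}$, the half-strip $|\Re\tau|\le1\le\Im\tau$, and the images of this half-strip under $\sigma\mapsto r-1/\sigma$ for $r=\pm1,\pm\frac13$. We claim that for large $Y$,
$$
U(Y)\ll Y^3\Big(U(0.95Y)+\sup_{Z\cap\{h\le CY\}}G^\sharp+E(CY)\Big).
$$
By symmetry it suffices to bound $G^\sharp(\tau)$ for $|\tau|\le1$ and $1/Y\le\Im\tau\le2/Y$. If $|\tau|\le0.95$, apply \eqref{line} at $-1/\tau$. The points defining $m(-1/\tau)$ lie in $Z$ or have height at most $0.95Y$. Otherwise $\tau=\pm1-1/\sigma$ with $12\le|\sigma|\le Y$, and we apply \eqref{step}. The points in the maximum have height at most $(|\sigma|+13)^2/(9\Im\sigma)\le Y/2$. Those defining $\mu(\sigma-j)$ lie in $Z$ if $\Im\sigma\ge1$, and have height at most $Y/2$ otherwise. This proves the claim. Iterating it $O(\log Y)$ times gives (b).
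\end{proof}

\subsection{The resonance}

Let $\chi(t)=\zeta^{\,t\bmod 8}$ for $t\in\Z[1/3]$. This is a character, and $\chi(9t)=\chi(t)$. Define
$$
(p^tF)(\sigma)=\chi(t)F(\sigma+t),\qquad(DF)(\sigma)=F(\sigma/9),
$$
so that $p^tD=Dp^{t/9}$. Put $\lambda=60\cdot3^{-\kappa}\zeta^2$. Because $\zeta^{-2}=-\zeta^2$, the relations \eqref{QS} read
$$
Q_{-1}=pQ_1,\qquad Q_{1/3}=\tfrac\lambda{60}p^{-3}DQ_{-3},\qquad Q_{-1/3}=-\tfrac\lambda{60}p^3DQ_3.
$$
Set $S_\pm=(1-p)R_\pm+5(1+p)R_0$. The first relation and \eqref{res} give
\begin{equation}\label{cob}
\begin{aligned}
(1-p)Q_3&=15(1+p)Q_{1/3}-(24+6p)Q_{-1/3}+S_+,\\
(1-p)Q_{-3}&=(6+24p)Q_{1/3}-15(1+p)Q_{-1/3}+S_-.
\end{aligned}
\end{equation}
For the columns $\mathbf Q=(Q_3,Q_{-3})$ and $\mathbf S=(S_+,S_-)$ we obtain
\begin{equation}\label{markov}
\begin{gathered}
(1-p)\mathbf Q=\lambda M(p)D\mathbf Q+\mathbf S,\\
M(p)=\frac1{20}\begin{pmatrix}8p^3+2p^4&5p^{-3}+5p^{-2}\\5p^3+5p^4&2p^{-3}+8p^{-2}\end{pmatrix}.
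\end{gathered}
\end{equation}
All coefficients of $M$ are positive, and all entries of $M(1)$ equal $1/2$.

Write $p_j=p^{9^{-j}}$, $M_j=M(p_j)$ and $F^{[j]}(\sigma)=F(9^j\sigma)$. Then \eqref{markov} becomes
$$
(1-p_j)\mathbf Q^{[j]}=\lambda M_j\mathbf Q^{[j-1]}+\mathbf S^{[j]}.
$$
Fix a Gevrey cutoff $0\le\varphi\le1$, equal to $1$ for $|t+\frac12|\le\eta$ and to $0$ for $|t+\frac12|\ge2\eta$, with $|\varphi^{(n)}|\le C^n(n!)^2$. For $\ell\ge1$ let $\varphi_\ell=\sum_{t\in9^{-\ell}\Z}\varphi(t)p^t$. Denote first components by $[\,\cdot\,]_1$. Telescoping gives
\begin{equation}\label{tele}
[\varphi_\ell M_\ell\cdots M_1\mathbf Q]_1=\lambda^{-\ell}\varphi_\ell\prod_{k=1}^\ell(1-p_k)\,Q_3^{[\ell]}+\mathcal RG,
\end{equation}
where
\begin{equation}\label{rem}
\mathcal RG=-\sum_{j=1}^\ell\lambda^{-j}\varphi_\ell\prod_{k=1}^{j-1}(1-p_k)\,[M_\ell\cdots M_{j+1}\mathbf S^{[j]}]_1.
\end{equation}

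\begin{lemma}\label{comb}
The left side of \eqref{tele} equals
$$
\sum_{t\in9^{-\ell}\Z}\chi(t)\big(b_+(t)Q_3(\sigma+t)+b_-(t)Q_{-3}(\sigma+t)\big),
$$
where $0\le b_\pm\le1$, the $b_\pm$ are supported in $[-\frac78-2\eta,2\eta]$, and $b_+(0)+b_-(0)\gg1$.

Let $|\Re\sigma-\frac32|\le\eta$ and $\Im\sigma=1/Y\le1$. After multiplication by $Y^{-\kappa/2}$, the three terms of \eqref{tele} at $\sigma$ become
\begin{equation}\label{btn}
\langle\mathfrak b_\sigma,G\rangle=\langle\mathfrak t_\sigma,G\rangle+\langle\mathfrak n_\sigma,L^3G\rangle\qquad(G\in\G).
\end{equation}
Here $\mathfrak b_\sigma$ is finitely supported in $\{h\le CY\}$, and $\mathfrak t_\sigma,\mathfrak n_\sigma$ are finitely supported in $\{h\le C9^\ell Y\}$. The masses of $\mathfrak b_\sigma,\mathfrak n_\sigma$ are $O(9^\ell)$. The mass of $\mathfrak t_\sigma$ is at most $9^{-\ell^2/2+O(\ell\log2\ell)}$.
\end{lemma}

\begin{proof}
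The coefficients in the first row of $M_\ell\cdots M_1$ form the joint law of a column and a shift $\xi=\sum_j9^{-j}\xi_j$, with $-3\le\xi_j\le4$. Thus $-\frac38\le\xi\le\frac12$, and $b_+(t)+b_-(t)$ is the expectation of $\varphi(t-\xi)$. In either row of $M$ the coefficient of $p^4$ is at least $1/10$. For large $\ell$, which is the only case we use, it follows that $\xi\ge\frac12-\eta$ with probability at least $c(\eta)>0$. This proves the first assertion.

The supports are given by \eqref{height}. We have $(F^{[j]})^\sharp(\sigma)=9^{-j\kappa/2}F^\sharp(9^j\sigma)$, so $\lambda^{-j}$ contributes a factor $60^{-j}$ to the masses. This bounds $\mathfrak n_\sigma$. Finally, the $O(9^\ell)$ coefficients of $\varphi_\ell\prod_{k\le\ell}(1-p_k)$ are differences of $\varphi$ of order $\ell$, with steps $9^{-1},\dots,9^{-\ell}$. They are at most $9^{-\ell(\ell+1)/2}\sup|\varphi^{(\ell)}|$.
\end{proof}

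\subsection{Flattening}

We need the following case of \cite[Lemma 4.1]{BIS}, which extends a lemma of Benoist and de Saxc\'e \cite{BdS}. Let $\mathsf P_\delta$ be the normalized indicator of the $\delta$-ball about the identity of $PSL(2,\R)$. Let $H^{(v)}$ denote the $v$-neighborhood of $H$.

\begin{lemma}\label{flat}
Given $\alpha,\vartheta>0$, there is $\gamma>0$ such that the following holds for all small enough $\delta$. Let $\omega$ be a symmetric probability measure supported in the unit ball of $PSL(2,\R)$. Suppose that $\|\omega*\mathsf P_\delta\|_2\ge\delta^{-\alpha}$, and that
$$
(\omega*\omega)(H^{(v)})\le\delta^{-\gamma}v^\vartheta
$$
for all $v\ge\delta$ and all proper closed connected subgroups $H$. Then
$\|\omega*\omega*\mathsf P_\delta\|_2\le\delta^\gamma\|\omega*\mathsf P_\delta\|_2$.
\end{lemma}

\section{Proof of Theorem \ref{non}}\label{s:non}

In this section we assume Theorem \ref{split}. For a measure $\nu$ with $\int w(h)^{1/2}d|\nu|<\infty$ put
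$$
f_\nu=L_1^3\int(\Im\tau)^{\kappa/2}e_\tau\,d\nu(\tau).
$$
Every Schwartz seminorm of the integrand is bounded by a polynomial in $h(\tau)$. So $f_\nu$ is a radial Schwartz function, and it vanishes to third order at each radius $\sqrt{3n}$. If $\nu$ annihilates $L^3\G$, then testing on $e_\tau(x)-\varepsilon\widehat{e_\tau}(x)$ gives $\widehat{f_\nu}=\varepsilon f_\nu$.

Since $\G_0$ has finite codimension, it suffices to show that the functions $f_\nu$ with $\nu$ annihilating $L^3\G_0$ form an infinite dimensional space.

\smallskip\noindent\emph{Approximate solutions.}
Let $\ell$ be large, let $Y=9^{10\ell}$, and put
$$
\sigma_n=\tfrac32+n9^{-2\ell}+i/Y,\qquad1\le n\le\ell^5.
$$
Denote the measures of Lemma \ref{comb} at $\sigma_n$ by $\mathfrak b_n,\mathfrak t_n,\mathfrak n_n$. By Lemma \ref{reduce}(b) and the Hahn--Banach theorem,
$$
\langle\mathfrak b_n,G\rangle=\langle\mathfrak z_n,G\rangle+\langle\mathfrak n'_n,L^3G\rangle\qquad(G\in\G),
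$$
for measures $\mathfrak z_n$ on $Z\cap\{h\le CY\}$ and $\mathfrak n_n'$ on $\{h\le CY\}$, both of mass at most $9^{O(\ell^2)}$. For $c\in\C^{\ell^5}$ write $\mathfrak z_c=\sum c_n\mathfrak z_n$, and similarly for the other measures.

Partition $Z\cap\{h\le CY\}$ into $O(\ell)$ Borel pieces, each contained in a disc $|\tau-\tau'|\le\frac14\Im\tau'$. On such a disc, $G$ differs from its Taylor polynomial of degree $\ell^3$ by $O(2^{-\ell^3})$ times its supremum on the doubled disc. Let $\mathcal C$ be the space of those $c$ for which the restriction of $\mathfrak z_c$ to every piece annihilates polynomials of degree at most $\ell^3$. Then $\dim\mathcal C\ge\ell^5-O(\ell^4)$. For $c\in\mathcal C$ with $\|c\|_\infty\le1$, we get from \eqref{basic}
\begin{align*}
|\langle\mathfrak n_c-\mathfrak n_c',L^3G\rangle|&=|\langle\mathfrak z_c-\mathfrak t_c,G\rangle|\\
&\le\big(2^{-\ell^3}9^{O(\ell^2)}+9^{-\ell^2/2+121\beta\ell^2+o(\ell^2)}\big)\|G\|_*\le9^{-\ell^2/3}\|G\|_*.
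\end{align*}

\smallskip\noindent\emph{Correction.}
For $G\in\G_0$, Theorem \ref{split} allows us to replace $\|G\|_*$ by $\|L^3G\|_\circ$. The functions $(\Im\tau)^{\kappa/2}w(h)^{-1/2}L^3G$ vanish at infinity. Apply the Hahn--Banach and Riesz theorems to each vector of an orthonormal basis of $\mathcal C$. We obtain measures $\mathfrak n''_c$, linear in $c\in\mathcal C$, such that
$$
\nu_c=\mathfrak n_c-\mathfrak n'_c-\mathfrak n''_c\ \text{ annihilates }L^3\G_0,\qquad
\int w(h)^{1/2}d|\mathfrak n''_c|\le9^{-\ell^2/4}\|c\|_\infty.
$$
It remains to show that $c\mapsto f_{\nu_c}$ is injective on $\mathcal C$.

\smallskip\noindent\emph{Non-vanishing.}
Suppose that $\|c\|_\infty=|c_n|=1$. The function $f_{\mathfrak n_n}(x)$ equals $Y^{-\kappa/2}\mathcal RG(\sigma_n)$ for $G(\tau)=e_\tau(x)$. By \eqref{res} and \eqref{rem}, $f_{\mathfrak n_c}$ is therefore a finite combination of Gaussians $e_\tau$ with
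\begin{equation}\label{atoms}
\tau=r-\frac1{9^{j'}(\sigma_{n'}+t)},\qquad r\in\{\pm3,\pm1,\pm\tfrac13\},\quad1\le j'\le\ell.
\end{equation}
Here $t\in9^{-\ell}\Z$ and $\frac12\le\Re(\sigma_{n'}+t)\le2$. The moduli of the coefficients add up to at most $9^{O(\ell)}$.

Take $r=3$, $n'=n$ and $j'=j=\lfloor\ell/10\rfloor$. The coefficients of these Gaussians have modulus at least $9^{-O(\ell)}|a(t)|$, where
$$
\sum_ta(t)p^t=\varphi_\ell\,(M_\ell\cdots M_{j+1})_{11}\prod_{k=1}^j(1-p_k).
$$
The last product has vanishing moments of order less than $j$. Hence
$$
\Big|\sum_ta(t)t^j\Big|=j!\,9^{-j(j+1)/2}\cdot\tfrac12\sum_t\varphi(t).
$$
The sum on the left has $O(9^\ell)$ terms, all with $|t|\le1$. So one of these Gaussians, say $e_{\tau_0}$, has a coefficient of modulus at least $9^{-\ell^2/100}$.

Put $y_0=\Im\tau_0\asymp9^{-j}/Y$. Any other choice of $(r,j',n',t)$ in \eqref{atoms} gives
$|\tau-\tau_0|\gg9^{-j-2\ell}\ge9^jy_0$.
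Also, every Gaussian occurring in $f_{\mathfrak n'_c}$ has $\Im\tau\gg9^jy_0$. Let $k=\lfloor\ell^{3/2}\rfloor$ and define
$$
I(f)=\frac{(2\pi y_0)^k}{(k-1)!}\int_0^\infty f(\sqrt u)\,u^{k-1}e^{-\pi i\overline{\tau_0}u}\,du.
$$
Then $I(e_\tau)=(2iy_0/(\tau-\overline{\tau_0}))^k$ and $|I(f)|\le2^k\sup|f|$. In particular $I(e_{\tau_0})=1$. For large $\ell$ we conclude that
$$
|I(f_{\nu_c})|\ge9^{-\ell^2/100}-9^{O(\ell^2)}(C9^{-j})^k-C2^k9^{-\ell^2/4}>0.
$$
Since $\dim\mathcal C\to\infty$ with $\ell$, Theorem \ref{non} follows. \qed

\section{Proof of Theorem \ref{split}}\label{s:split}

We will find absolute constants $c_1,c_2>0$. Then $\eta$ is chosen small in terms of them, and $\beta\le\eta/16$ is chosen last, smaller than several absolute constants. Throughout this section $G\in\G$ satisfies
\begin{equation}\label{norm}
\|G\|_*\le1,\qquad\|L^3G\|_\circ\le1.
\end{equation}
It suffices to find $Y_0$, independent of $G$, such that
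\begin{equation}\label{goal}
\|G\|_{\{h\le Y\}}\le\tfrac12w(Y)\qquad\text{for }Y\ge Y_0.
\end{equation}
Indeed, the functions satisfying \eqref{norm} are uniformly Lipschitz on $\{h\le Y_0\}$. Let $\G_0$ consist of the functions which vanish on a sufficiently fine finite net in this set. For them \eqref{norm} implies \eqref{goal} for every $Y\ge1$. So $\|G\|_*\le\frac12\max(\|G\|_*,\|L^3G\|_\circ)$ on $\G_0$. Both norms are finite, and the theorem follows.

From now on $Y$ is large, and
$$
y=\lg Y,\qquad\rho=\rho(Y)=Y^{-(4-\eta)\beta},\qquad\ell=\lceil(4+\eta)\beta y\rceil.
$$
A quantity is \emph{negligible} if it is $O(Y^{-10}w(Y))$. For instance, $Y^Cw(Y)^{3/4}$ is negligible.

We first show that $G$ can only be large within distance $\rho$ of $\pm1$. That part of $G$ is the obstruction to \eqref{goal}. It is almost invariant under one parabolic element, and we remove it using a second family of parabolic elements.

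\subsection{Location of the obstruction}

\begin{lemma}\label{cusps}
There is $\theta_0\in(0,10^{-3})$ such that $G^\sharp(z)$ is negligible if $\Im z=1/Y$ and one of the following holds: $|z|\le\theta_0$, or $\rho/4\le|z-1|\le\theta_0$, or $\rho/4\le|z+1|\le\theta_0$.
\end{lemma}

\begin{proof}
Let $F$ be holomorphic of polynomial growth, and let $\Im\tau\ge1$. Integrate $F(z)/(1-e^{-3\pi i(z-\tau)})$ around the half-strip $|\Re(z-\tau)|\le\frac13$, $\Im z\ge\frac12$. We get
$$
|F(\tau)|\ll\sup_{|x-\Re\tau|\le1/3}|F(x+\tfrac i2)|+\int_{1/2}^\infty\frac{|LF(\Re\tau-\frac13+iv)|}{1+e^{3\pi(v-\Im\tau)}}\,dv.
$$
Applying this to $L^2G$, $LG$ and $G$ gives $m(\tau)\ll(\Im\tau)^Cw(\Im\tau)^{1/2}$ for $\Im\tau\ge1$. If $|z|\le\theta_0$, then \eqref{line} at $-1/z$ yields
$$
G^\sharp(z)\ll Y^3w(4\theta_0^2Y)+Y^Cw(Y)^{1/2}.
$$
By \eqref{basic} this is negligible when $\theta_0$ is small.

In the other cases write $z=\pm1-1/\sigma$ with $9^{n-1}<|\sigma|\le9^n$. Then $n\le(4-\eta)\beta y+2$ and $\Im\sigma=|\sigma|^2/Y\le1$. Lemma \ref{reduce}(a) gives
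$$
G^\sharp(z)\ll Y^C9^{n^2/2}\big(w(9^{-n}Y)+w(Y)^{1/2}\big).
$$
The second term is negligible, since $9^{n^2/2}\ll Y^Cw(Y)^{8\beta}$. For the first, $\beta\le\eta/16$ implies
$$
\tfrac12n^2+\beta(y-n)^2-\beta y^2\le-\tfrac14n\eta\beta y+2n.
$$
So it is $O(Y^{C-n\eta\beta/4}w(Y))$, with $C$ independent of $n$. Since $n\ge\lg(1/\theta_0)$, this is negligible when $\theta_0$ is small.
\end{proof}

\begin{lemma}\label{conc}
\textup{(a)} There is a finite set $\Sigma\subset\R$ such that $m(\tau)$ is negligible whenever $\Im\tau=1/Y$ and $\operatorname{dist}(\Re\tau,\Sigma+\frac23\Z)\ge C\rho$.

\textup{(b)} There is an absolute $c_1\in(0,1]$ such that the norm of $G$ on the set $\{h\le Y,\ |\tau-1|\ge\rho,\ |\tau+1|\ge\rho\}$ is $O(Y^{-c_1\beta}w(Y))$.
\end{lemma}

\begin{proof}
(a) Define finite sets by $\Sigma_0=\{\pm1\}$ and
$$
\Sigma_{j+1}=\{\pm1\}\cup\{x:\theta_0/2\le|x|\le2,\ -1/x\in\Sigma_j+\tfrac23\Z\}.
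$$
Let $b=-2\beta\lg(1-\theta_0)>0$. We claim that for suitable constants $C_j$,
$$
G^\sharp(z)\ll_j(Y^{1-jb}+Y^{-10})w(Y)
$$
if $|\Re z|\le1$, $\Im z=1/Y$ and $\operatorname{dist}(\Re z,\Sigma_j)\ge C_j\rho$.

For $j=0$ this follows from \eqref{basic}. To pass from $j$ to $j+1$, we may assume by Lemma \ref{cusps} that $\theta_0^2\le|z|^2\le1-\theta_0$. Then $G^\sharp(z)\ll m(-1/z)+E(CY)$. If $C_{j+1}$ is large, the claim for $j$ applies to the points defining $m(-1/z)$, with $|z|^2Y$ in place of $Y$. As $w(|z|^2Y)\ll Y^{-b}w(Y)$, the claim follows. Take $\Sigma=\Sigma_j$ with $jb\ge11$.

(b) The set $\{h\le Y/2\}$ contributes at most $w(Y/2)$. By symmetry it remains to consider points with $|\tau|\le1$, $1/Y\le\Im\tau\le2/Y$, at distance at least $\rho/2$ from $\pm1$. Those within $\theta_0$ of $0$ or $\pm1$ contribute $O(Y^{-9}w(Y))$, by Lemma \ref{cusps}.

Suppose the distance to $\pm1$ is between $\theta_0$ and $1/200$. Apply Lemma \ref{reduce}(a) with $9^{n-1}<|\sigma|\le9^n$. Here $n$ is bounded, and the heights in the maximum are at most $99Y/|\sigma|\le Y/2$. The elements of $\Gamma_n$ preserve area, so the contribution is $O(w(Y/2))$.

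At the remaining points $\theta_0\le|\tau|\le0.996$. Apply \eqref{line} at $-1/\tau$. Again boundedly many isometries occur, and the heights are at most $0.995Y$. The contribution is $O(w(0.995Y))$. By \eqref{basic} we may take $c_1=-2\lg0.995$.
\end{proof}

\subsection{A relation between translates}

Set $G_r(\theta)=G(r+\theta)$ for $r\in\Lambda$, and
$$
W=w((1+\eta)^5Y)\ll Y^{5\eta\beta}w(Y),\qquad R=9^\ell\rho\asymp Y^{2\eta\beta}.
$$
For $0\le j\le4$ let
$$
\T_j=\{\theta:|\Re\theta|\le10^j\rho,\ \ (1+\eta)^{-j}\le Y\Im\theta\le2^{j+1}\}.
$$
By \eqref{line}, $\|G_3\|_{\T_4}\ll W$. Applying \eqref{line} at $-1/(\pm\frac13+\theta)$ gives
\begin{equation}\label{third}
\|G_{\pm1/3}\|_{\{|\theta|\le1/100,\ Y\Im\theta\ge(1+\eta)^{-5}\}}\ll w((1+\eta)^5Y/3)\ll Y^{-\beta}W.
\end{equation}
Choose cutoffs $0\le\psi_1,\psi_2\le1$ which are fixed smooth functions of $(\Re\theta/\rho,\,Y\Im\theta)$. We require that $\psi_1$ equal $1$ on $\T_0$ and be supported in $\T_1$, and that $\psi_2$ equal $1$ on $\T_2$ and be supported in $\T_3$. Put
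$$
\Phi_k=\psi_kG_3/W\quad(k=1,2),\qquad
g_t=\begin{pmatrix}1-2t/3&4t/9\\-t&1+2t/3\end{pmatrix}.
$$
Then $\|\Phi_k\|\ll1$. The $g_t$ are the unipotent elements fixing $2/3$.

\begin{lemma}\label{rel}
We have
$$
W^{-2}\|G_3\|_{\T_0}^2\ll RY^{-c_1\beta}+\sum_{t\in9^{-\ell}\Z,\ 0<|t|\le100\rho}|(\Phi_2|g_t,\Phi_1)|.
$$
\end{lemma}

\begin{proof}
For $\theta\in\T_1$ apply \eqref{btn} at $\sigma=-1/(\theta-\frac23)$. We have $\Re\sigma=\frac32+O(\rho)$ and $\Im\sigma\asymp1/Y$. The term with $\mathfrak n_\sigma$ is $O(9^\ell w(C9^\ell Y)^{1/2})$, which is negligible. The term with $\mathfrak t_\sigma$ is at most
$$
9^{-\ell^2/2+O(\ell\log\ell)}w(C9^\ell Y)=9^{-\ell(\ell/2-2\beta y-\beta\ell)+O(y\log y)}w(Y).
$$
This too is negligible, because $\ell/2-2\beta y-\beta\ell\ge\eta\beta y/8$. Next,
$$
-1/(\sigma+t)=g_t\theta-\tfrac23,\qquad(\theta-\tfrac23)(\sigma+t)=-(1+\tfrac{2t}3-t\theta).
$$
So for some constants $u_t$ of modulus one,
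\begin{equation}\label{sum}
\Big\|\sum_tu_t\big(b_+(t)G_{7/3}+b_-(t)G_{-11/3}\big)\big|g_t\Big\|_{\T_1}\ll Y^{-9}W.
\end{equation}
For $t$ in the support of $b_\pm$ and $\theta\in\T_1$, we have $(1+\eta)^{-4}\le Y\Im g_t\theta\le30$ and $-1\le\Re g_t\theta\le\eta$.

Consider first the terms with $|t|>100\rho$. Then $|g_t\theta|\ge2\rho$. If $|g_t\theta+\frac23|\le2\rho$, then $\Im g_t\theta\ge3/Y$. Hence \eqref{line}, \eqref{norm} and Lemma \ref{conc}(b), applied at $(1+\eta)^5Y$, show that each such term has norm $O(Y^{-c_1\beta}W)$ on $\T_1$. Only $O(R)$ of the sets $g_t\T_1$ come within $C\rho$ of $\Sigma+\frac23\Z$. By Lemma \ref{conc}(a), all the other terms together contribute $O(Y^{-8}W)$.

Now let $|t|\le100\rho$, so that $g_t\T_1\subset\T_2$. By quadratic interpolation in $r$, the function $G_r-\frac{9r^2-1}{80}G_3$ is a combination of $G_{\pm1/3}$ and translates of $L^3G$. Using \eqref{third}, we deduce from \eqref{sum} that
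$$
\Big\|\sum_{|t|\le100\rho}u_t\big(\tfrac35b_+(t)+\tfrac32b_-(t)\big)\Phi_2|g_t\Big\|_{\T_1}\ll RY^{-c_1\beta}.
$$
Take the inner product with $\Phi_1$. The coefficient at $t=0$ is bounded below by Lemma \ref{comb}, and $(\Phi_2,\Phi_1)\ge W^{-2}\|G_3\|_{\T_0}^2$.
\end{proof}

\subsection{Vanishing of the obstruction}

\begin{proposition}\label{gap}
There is an absolute $c_2>0$ such that, if $\beta$ is small enough, then
$$
|(\Phi_2|g_t,\Phi_1)|\ll Y^{-c_2\beta}\qquad(t\in9^{-\ell}\Z,\ 0<|t|\le100\rho).
$$
\end{proposition}

\begin{proof}
Put $N=\lfloor Y^{\beta/2}\rfloor$, $q=9^{\ell+1}$ and $\delta=Y^{-4}$. Then $Y^{4\beta}\le q\le N^{10}$.

\smallskip\noindent\emph{Step 1: almost invariance.}
In the coordinate $\theta=-1/\sigma$, the operator $p$ becomes a unitary operator $P$. Up to a constant, $PF=F|u$ with $u=\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$. By \eqref{cob} and \eqref{third}, $\|(1-P)G_3\|_{\T_4}\ll Y^{-\beta}W$. For $|a|\le N$, the map $u^a$ sends $\T_3$ into $\T_4$ and changes $\psi_k$ by $O(N\rho)$. Therefore
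$$
\|P^a\Phi_k-\Phi_k\|\ll NY^{-\beta}+N\rho\ll Y^{-\beta/2}.
$$
Define $TF=N^{-1}\sum_{a=1}^NP^a((P^aF)|g_t)$. Then
\begin{equation}\label{T}
|(\Phi_2|g_t,\Phi_1)|\ll\|T\Phi_2\|+Y^{-\beta/2}.
\end{equation}

\smallskip\noindent\emph{Step 2: freeness.}
We claim that the elements $x_a=u^ag_tu^a$, $1\le a\le N$, freely generate a subgroup of $PSL(2,\R)$. In the coordinate $\sigma$, the element $u$ is translation by $1$, and $g_t$ has trace $2$ and lower left entry $c=-4t/9$. Since $9^\ell t$ is a nonzero integer, the $3$-adic absolute value of $c$ satisfies $|c|_3\ge9/|t|>2N$.

Let $\mathcal D\subset\mathbb Q_3$ be the closed disc of radius $1/|c|_3$ about $g_t\infty$. It contains $g_t^{-1}\infty=g_t\infty-2/c$. The identity
$$
(g_t\sigma-g_t\infty)(\sigma-g_t^{-1}\infty)=-c^{-2}
$$
shows that $g_t^{\pm1}$ maps the complement of $\mathcal D$ into $\mathcal D$. Hence $x_a^{\pm1}$ maps the complement of $\mathcal D\mp a$ into $\mathcal D\pm a$. These $2N$ discs are disjoint, and the claim follows by ping-pong.

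Let $J=\operatorname{diag}(\rho^{1/2},\rho^{-1/2})$, and let $\omega$ be the law of $J^{-1}x_ax_{a'}^{-1}J$ for independent uniform $a,a'$. The matrix $J^{-1}g_tJ$ is bounded, and $J^{-1}u^aJ=1+O(N\rho)$. So $\omega$ is symmetric and supported within $O(N\rho)$ of the identity. We use only powers $\omega^{*n}$ with $n=O(1/\beta)$. For large $Y$ these are supported in an arbitrarily small ball. By Kesten's theorem \cite{Ke}, every atom of $\omega^{*n}$ has mass at most $(8/N)^n$.

\smallskip\noindent\emph{Step 3: flattening.}
Let $H$ be a proper closed connected subgroup. It is solvable, so commutators in $H$ have trace $2$. Let $n\ge1$ and $v\le q^{-17n}$, let $x$ be near the identity, and set
$$
\mathcal X=\{g\in\operatorname{supp}\omega^{*n}:gx\in H^{(v)}\}.
$$
If $g'\in\mathcal X$, the elements of $\mathcal Xg'^{-1}$ lie within $O(v)$ of $H$, and are words of length at most $4n$ in the $J^{-1}x_aJ$. The matrices $qx_a^{\pm1}$ are integral. Thus the commutator of two such words has trace in $q^{-16n}\Z$. This trace is $2+O(v)$, so it equals $2$. The two words then have a common eigenvector and generate a solvable subgroup of a free group. So they commute.

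It follows that $\mathcal Xg'^{-1}$ lies in a cyclic subgroup. Hence $\#\mathcal X\le8n+1$ and $\omega^{*n}(\mathcal X)\ll N^{-n}$. Averaging over $x$ gives $\omega^{*n'}(H^{(v)})\ll N^{-n}$ for $n\le n'=O(1/\beta)$.

Let $n_1=\lceil1/\beta\rceil$. For $\delta\le v\le1$ take $n=\lfloor\log(1/v)/(17\log q)\rfloor\le n_1$. The last bound is trivially true also for $n=0$. We obtain
$$
\omega^{*n'}(H^{(v)})\le CNv^{1/170}\le Y^\beta v^{1/170}\qquad(v\ge\delta,\ n_1\le n'=O(1/\beta)).
$$
Let $\gamma$ be the absolute constant of Lemma \ref{flat} for $\alpha=1/32$ and $\vartheta=1/170$, and assume $\beta\le\gamma$. Start from $\|\omega^{*n_1}*\mathsf P_\delta\|_2\ll\delta^{-3/2}$ and apply that lemma at most $\lceil2/\gamma\rceil$ times. We find $n\le C_1/\beta$, with $C_1$ absolute, such that
\begin{equation}\label{flattened}
\|\omega^{*n}*\mathsf P_\delta\|_2\le Y^{1/8}.
\end{equation}

\smallskip\noindent\emph{Step 4: the matrix coefficient.}
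Put $\Psi=\Phi_2|J$ and $K(g)=|(\Psi|g,\Psi)|$. The support of $\Psi$ is bounded in $\C$ and has hyperbolic area $O(Y)$. Near it, \eqref{basic} and \eqref{line} give $(G_3|J)^\sharp\ll YW$. By Cauchy's estimates, $\|\Psi|g-\Psi\|\ll Y^3\delta$ for $g$ in the $\delta$-ball. So $K$ changes by $O(Y^{-1})$ under right multiplication by such $g$. We claim that on the unit ball $B$,
\begin{equation}\label{L2}
\|K\|_{L^2(B)}\ll Y^{-1/4}.
\end{equation}

Take Fourier transforms in the horizontal variable, and split $\Psi=\Psi_{\rm lo}+\Psi_{\rm hi}$ at the frequency $|\xi|=Y^{1/2}$. Put $F(\theta)=-i\int_0^1G_3(\theta+iv)\,dv$, so that $G_3=F'+G_3(\cdot+i)$. With an absolute constant $C_2$, \eqref{line} and \eqref{norm} give
$$
\|F\|_{\T_3}\ll\int_0^1(1+vY)\,w\Big(\frac{C_2Y}{1+vY}\Big)dv+Y^Cw(Y)^{1/2}\ll\frac{w(C_2Y)}Y.
$$
Here we used that $w(X/a)\le a^{-\beta\lg X}w(X)$ for $1\le a\le X$. Now
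$$
W\Phi_2=\partial_x(\psi_2F)-(\partial_x\psi_2)F+\psi_2G_3(\cdot+i),
$$
and the cutoff corresponds to the frequency $Y^{1/2}/\rho$ in $\theta$. For small $\beta$ we get
$$
\|\Psi_{\rm lo}\|\ll\frac{Y^{1/2}}\rho\cdot\frac{w(C_2Y)}{YW}\ll Y^{-1/4}.
$$

For the other part, write $g$ as a rotation $g'\in SO(2)$ times the map $z\mapsto a(z+x)$. On $B$, Haar measure is comparable to $dg'\,dx\,da/a$. Let $A(\xi)$ and $A_{\rm hi}(\xi)$ be the squared vertical $L^2$ norms of the Fourier transforms of $\Psi|g'$ and $\Psi_{\rm hi}$. Both have integral $O(1)$. The Plancherel and Cauchy--Schwarz inequalities give
\begin{align*}
\iint|(\Psi|g,\Psi_{\rm hi})|^2\,dx\,\frac{da}a&\le\iint A(\xi/a)A_{\rm hi}(\xi)\,d\xi\,\frac{da}{a^2}\\
&\ll\int\frac{A_{\rm hi}(\xi)}{|\xi|}\,d\xi\ll Y^{-1/2}.
\end{align*}
This proves \eqref{L2}.

\smallskip\noindent\emph{Step 5: conclusion.}
The operator $T^*T$ is positive. By Jensen's inequality, \eqref{flattened} and \eqref{L2},
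$$
\|T\Phi_2\|^{2n}\ll((T^*T)^n\Phi_2,\Phi_2)\le\int K\,d\omega^{*n}\ll Y^{1/8}Y^{-1/4}+Y^{-1}.
$$
So $\|T\Phi_2\|\ll Y^{-\beta/(16C_1)}$, and \eqref{T} gives the proposition.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{split}.}
Let $c=\min(c_1,c_2)$, and choose $\eta<c/12$. The sum in Lemma \ref{rel} has $O(R)$ terms. Hence Proposition \ref{gap} gives
$$
\|G_3\|_{\T_0}\ll R^{1/2}Y^{-c\beta/2}W\ll Y^{(6\eta-c/2)\beta}w(Y).
$$
By quadratic interpolation and \eqref{third}, the same bound holds for $G_{\pm1}$. The set $\{h\le Y\}$ is covered by $\pm1+\T_0$, the set $\{h\le0.6Y\}$, and the set in Lemma \ref{conc}(b). Therefore $\|G\|_{\{h\le Y\}}=o(w(Y))$, uniformly over $G$ satisfying \eqref{norm}. This is \eqref{goal}. \qed

\section{Even dimensions and a conjecture}

The parity of $d$ enters through the identity $\zeta^{-2}=-\zeta^2$, which makes the coefficients in \eqref{markov} positive. For even $d$ one column of $M$ changes sign. Then $M(1)$ is nilpotent, and the proof of the lower bound in Lemma \ref{comb} fails. We have also used that $\tau\mapsto-1/\tau$ maps $\Lambda\cap[-1,1]$ into $\Lambda$, which is special to $k=3$.

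Theorem \ref{non} gives a negative answer to the question of \cite{CKMRV}, but it does not determine all pairs $(d,k)$ for which uniqueness fails. The nilpotency of $M(1)$ suggests the following statement, which we have not proved.

\begin{conj}
For even $d$, the radial Schwartz functions on $\R^d$ which vanish to third order at all radii $\sqrt{3n}$, together with their Fourier transforms, form a finite dimensional space.
\end{conj}

\end{document}
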